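\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\prf}{\noindent{\it Proof:} }
\newcommand{\prfe}{\hfill$\Box$\medskip}

\title{Black holes from smooth small data\\ for the Einstein-Vlasov system\\ with negative cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A negative cosmological constant confines self-gravitating collisionless matter, so that a weak gravitational field cannot decay by dispersion. We show that it need not remain weak. We construct spherically symmetric data for the Einstein-Vlasov system with massive particles which tend to the data of anti-de Sitter space together with all their derivatives, and whose developments contain a trapped sphere. The data of mass of order $\eps$ collapse within a time $O(\eps^{-1}|\log\eps|^{12})$. This proves the anti-de Sitter instability conjecture for this system in the smooth topology.
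\end{abstract}

\section{Introduction}

A large cloud of particles which interact only through gravity is described by a density $f$ on phase space. In Newtonian physics $f$ solves the Vlasov-Poisson system
\[
\partial_tf+\xi\cdot\nabla_xf-\nabla_x\Phi\cdot\nabla_\xi f=0,\qquad \Delta\Phi=4\pi\int f\,d\xi,
\]
whose classical solutions never become singular \cite{LP,Pf}. The same is true in Nordstr\"om's scalar theory of gravity \cite{Ca}. In general relativity $f$ is constant along timelike geodesics and the metric satisfies
\begin{equation}\label{EV}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}+\Lambda g_{\mu\nu}=8\pi T_{\mu\nu}[f].
\end{equation}
This is the Einstein-Vlasov system, and it admits gravitational collapse.

The theorems on the non-relativistic limit, due to Calogero and Lee \cite{CL} for Nordstr\"om's theory and to Rein and Rendall \cite{RR2,Re} for Einstein's, control weak fields on bounded intervals of time. They leave open whether a weak field stays weak. For small data the answer is positive if $\Lambda=0$, because the matter disperses \cite{RR1,FJS,LT}, and it is positive near expanding solutions with $\Lambda>0$ \cite{Ri}. If $\Lambda<0$ the ground state is anti-de Sitter space (AdS), in which every particle returns periodically. Dafermos and Holzegel \cite{DH} conjectured that arbitrarily small perturbations of AdS form black holes; see also \cite{An}. The computations of Bizo\'n and Rostworowski \cite{BR} for a scalar field indicate that this happens for smooth small data, after a time inversely proportional to the mass.

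Moschidis proved the conjecture for null dust with an inner mirror \cite{M1} and for massless Vlasov matter \cite{M2}. His data consist of very thin beams. They are small in a scale invariant norm which measures the concentration of mass and does not control derivatives. To our knowledge, collapse from data which are small in every $C^k$ norm has not been proved for any matter model. The purpose of this paper is to prove it for massive Vlasov matter.

The argument has two parts. We first construct a smooth oscillating shell of small mass which is in resonance with a radial light ray. For a long time it blueshifts and compresses, at an exponential rate, all fast matter near that ray. We then place near the ray a train of beams whose amplitude is so small that all derivatives are negligible. The shell amplifies the beams until their mutual interaction takes over. From then on each beam feeds those behind it, and the last one collapses.

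The transfer of energy to trailing beams, and the use of a last beam to produce the trapped sphere, are ideas of Moschidis \cite{M1,M2}; compare also \cite{DFLY}. The resonance is a gravitational analogue of the one in a cavity with a vibrating wall \cite{LlP}. The confinement of the shell follows the method used for concentrated vortices \cite{MP}, and the recursion for the beams resembles the model equation in \cite{El}. The new points are the self-gravitating resonant shell and a cascade with so few scales that the shell lives long enough to prepare it from smooth data.

In Section 2 we reduce the system and state the results. Section 3 contains the preliminaries and the construction of the shell. In Section 4 we add the beams and prove the collapse.

\section{Derivation of the reduced system and main results}

We set $\Lambda=-3$ and normalize the gravitational constant, the speed of light and the particle mass to one. In Schwarzschild coordinates a spherically symmetric metric is
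\[
g=-e^{-2\delta}A\,dt^2+A^{-1}dr^2+r^2d\omega^2,\qquad A=1+r^2-\frac{2m}{r}.
\]
AdS corresponds to $m=\delta=0$. Put $r=\tan\psi$ and
\[
b=\frac1{r(1+r^2)}=\frac{\cos^3\psi}{\sin\psi},\quad B=1-2mb,\quad c=e^{-\delta}B,\quad
U=\frac1{\cos^2\psi}+\frac{L^2}{\sin^2\psi}.
\]
Thus $c$ is the speed of radial light rays in the coordinates $(t,\psi)$. Let $p$ be the momentum conjugate to $\psi$. A particle with angular momentum $L$ moves with the Hamiltonian $H=e^{-\delta}E$, where
\begin{equation}\label{part}
E=\sqrt{BU+B^2p^2},\qquad v=\frac{Bp}E,\qquad \dot\psi=cv,\qquad 1-v^2=\frac{BU}{E^2}.
\end{equation}
The function $F=8\pi^2Lf$ is constant along the motion, and $d\nu=F\,d\psi\,dp\,dL$ is the conserved particle number. With $\varrho_i=\iint Ev^iF\,dp\,dL$, the equations (\ref{EV}) become
\begin{equation}\label{field}
m_\psi=\varrho_0,\qquad \delta_\psi=-\frac bB(\varrho_0+\varrho_2),\qquad m_t=-c\varrho_1,
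\end{equation}
with $m=0$ at $\psi=0$ and $\delta=0$ at $\psi=\pi/2$. The matter will be contained in a bounded region at each time, and outside it the metric is Schwarzschild-AdS with constant mass. So the usual reflecting condition at infinity holds automatically.

The datum is a function $f^{\rm in}(x,\xi)\ge0$ on $T^*\R^3$, where $r=|x|$, $p=(1+r^2)\,x\cdot\xi/r$ and $L=|x\wedge\xi|$. By (\ref{field}) it determines the initial metric and second fundamental form, and the constraints are satisfied. We set
\[
\|f^{\rm in}\|_k=\sum_{|\alpha|\le k}\sup\,(1+|\xi|)^k|\partial^\alpha f^{\rm in}|.
\]
Throughout, $\eps>0$ is small and $\ell=\log(1/\eps)$. We write $X\lesssim Y$ if $X\le CY$ with a constant independent of $\eps$ and of all indices and parameters, and $X\asymp Y$ if also $Y\lesssim X$. The symbol $o(1)$ refers to $\eps\to0$. Both theorems concern spherically symmetric data $f^{\rm in}_\eps\in C_c^\infty$ which are supported in a fixed annulus $0<r_-\le|x|\le r_+$, have mass $\asymp\eps$, and satisfy
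\begin{equation}\label{small}
\|f^{\rm in}_\eps\|_k\le C_k\,\eps\,\ell^{C_k}\qquad\text{for every }k.
\end{equation}
By (\ref{field}), the geometric data then converge to those of AdS in every $C^k$ norm.

\begin{theorem}\label{T1}
There is $\kappa>0$ such that, for all small $\eps$, there are data as above whose solution exists for $0\le t\le4\ell^{12}/\eps$ and contains a radial light ray, reflected at infinity, whose frequency satisfies
\[
\log\big(E(t)/E(0)\big)=(\kappa+o(1))\,\eps t+O(\eps).
\]
\end{theorem}

The main result is the following.

\begin{theorem}\label{T2}
For all small $\eps$ there are data as above whose development contains a trapped sphere. More precisely, the solution exists in Schwarzschild coordinates up to a time $t_*\le4\ell^{12}/\eps$, and a trapped sphere lies in the future domain of dependence of a ball in $\{t=t_*\}$.
\end{theorem}

By Raychaudhuri's equation $r$ decreases along the outgoing light rays from a trapped sphere, so they do not reach infinity. We do not claim that collapse is generic. We also note that the momentum support in Theorem \ref{T2} is compact for each $\eps$ but not uniformly bounded, which is the reason for including the weights in (\ref{small}).

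\section{Preliminaries and proof of Theorem \ref{T1}}

We use two general facts, valid for any $\Lambda$. First, smooth data with compact momentum support have a unique maximal globally hyperbolic development, and Cauchy stability holds \cite{CB,Ri}. The second is the extension principle of Dafermos and Rendall \cite{DR}:
\begin{itemize}
\item[(EP)] In spherical symmetry, suppose that a characteristic rectangle without its future vertex lies in the development, has finite volume, and that $r$ is bounded above and below on it by positive constants. Then the vertex also lies in the development.
\end{itemize}

\begin{lemma}\label{cont}
Suppose that on $[0,T)$ we have $B\ge1/2$, $\delta$ is bounded, and the support of $F$ stays in a compact subset of $\{0<\psi<\pi/2\}$ in phase space. Then the solution extends beyond $T$.
\end{lemma}

\prf Near the centre the metric is AdS, and near infinity it is Schwarzschild-AdS. Since $c$ is bounded above and below, every remaining point of $\{t=T\}$ is the vertex of a small rectangle to which (EP) applies. As $A>0$ there, the coordinates can be continued. \prfe

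It is convenient to unfold the radial light rays. Extend $c$ to an even, $\pi$-periodic function of $\varphi\in\R$; it is $C^2$ because $b$ vanishes to third order at $\pi/2$. A {\it ray} is a solution of $\dot\varphi=c(t,\varphi)$. Its position is $\psi={\rm dist}(\varphi,\pi\mathbb Z)$. It is ingoing ($v=-1$) for $\varphi\in(-\pi/2,0)$ and outgoing ($v=1$) for $\varphi\in(0,\pi/2)$, modulo $\pi$. If $y(t,\varphi)$ is increasing in $\varphi$ and constant along rays, then $E=By_\varphi$ is the frequency of the rays, up to a constant factor on each of them.

Differentiating $E$ and $1-v^2$ and using (\ref{field}), we find
\begin{align}
\frac d{dt}\log E&=\frac{cb}B\iint E'(v'-v)(1-vv')F'\,dp'dL',\label{Edot}\\
\dot v&=-c(1-v^2)\Big(\frac{U_\psi}{2U}+\frac{b(\varrho_2-v\varrho_1)-mb_\psi}B\Big).\label{vdot}
\end{align}
Primes refer to the particles of the gas. Equation (\ref{Edot}) holds for rays as well. We call the increment of $\log E$ the {\it gain}. Since $c|v'-v|F'$ is the flux of particles across the world line, (\ref{Edot}) says that the gain is the integral with respect to $d\nu'$ of the sum, over all crossings, of
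\begin{equation}\label{cross}
{\rm sign}(v'-v)\,\frac bB\,E'(1-vv').
\end{equation}

\medskip
\noindent{\bf Free orbits.} In AdS the energy is $e=\sqrt{U+p^2}$. For $L>0$ and $e>1+L$, (\ref{part}) gives
\begin{equation}\label{orbit}
\sin^2\psi=s_0-s_1\cos2\theta,\quad\dot\theta=1,\quad s_0=\frac{e^2+L^2-1}{2e^2},\quad s_1^2=s_0^2-\frac{L^2}{e^2},
\end{equation}
with $s_1>0$. The variables $z=(\theta,e)$ are canonical, and all orbits have period $\pi$. For a free ray $\sin^2\psi=(1-\cos2\varphi)/2$. The difference of $\sin^2\psi$ for two free motions is therefore a constant plus a harmonic in $2t$. If it changes sign, it has two simple zeros per period, with opposite slopes.

Let $\langle\cdot\rangle$ denote the average over a period. Put $h=(1+v^2)b$, with $v=p/e$ for particles. Given two motions, let $h_>$ be the value of $h$ for the one with larger $\psi$. Expanding $H$ to first order in the matter gives
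\begin{equation}\label{H1}
H=e-\int ee'h_>\,d\nu'+\dots
\end{equation}
Define
\[
P(e)=e^2\langle h\rangle,\qquad \omega(e)=-\tfrac12P'(e),\qquad k(\vartheta)=-e\langle h_>\rangle,
\]
where $k$ refers to the orbit $\theta=t+\vartheta$ and the ray $\varphi=t$. We shall see that a thin shell of $\eps$ particles changes its own phase velocity by $\eps\omega$ and that of the ray by $\eps k$.

\begin{lemma}\label{res}
The number $\pi k'(\vartheta)$ is the sum of (\ref{cross}), with $B=1$, over the two crossings of the ray with the orbit. There are $L_*>0$, $e_*>1+L_*$ and $\vartheta_*$ such that, for this orbit, $k(\vartheta_*)=\omega(e_*)$ and $\kappa:=k'(\vartheta_*)>0$.
\end{lemma}

\prf Shift time so that $\theta=t$ and $\varphi=t-\vartheta$. Let the indices $1$ and $2$ refer to the crossings with the ingoing and the outgoing ray, and let $v_i$ be the velocities of the particle. The crossing times satisfy $dt_1/d\vartheta=1/(1+v_1)$ and $dt_2/d\vartheta=1/(1-v_2)$. Differentiating $\int_{t_1}^{t_2}h\,dt+\int_{t_2}^{t_1+\pi}2b\,dt$ we obtain
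\[
\pi k'=e\big[(1+v_1)b_1-(1-v_2)b_2\big],
\]
which is the first claim. The slopes at the two zeros are opposite, that is,
\[
(1+v_1)\sin2\psi_1=(1-v_2)\sin2\psi_2=:\Delta>0 .
\]
Hence $\pi k'=\frac12e\Delta(r_1^{-2}-r_2^{-2})$. This vanishes only if the crossings are symmetric about $\varphi=0$, which by (\ref{orbit}) means $\sin2\vartheta=0$. So $k$ is not constant, and it takes every value strictly between its extremes at a point where $k'>0$.

Take $L_*$ small. The circular orbit has $r^2=L_*$, so that $P(1+L_*)\ge L_*^{-1/2}$, while (\ref{orbit}) gives $P(2)\lesssim\log(1/L_*)$. Thus $\omega(e)>0>\max k$ for some $e$. As $e\to\infty$ we have $\sin^2\psi\to\sin^2\theta$, and Fatou's lemma gives $P/e^2\to\infty$. So $\omega(e)/e$ is unbounded below. But $k(\pi/2)\ge-Ce$, because for $\vartheta=\pi/2$ the ray and the particle are never near the centre together. Thus $\omega(e)<\max k$ for some $e$. The sets $\{e:\omega\ge\max k\}$ and $\{e:\omega\le\min k\}$ are closed and disjoint, and the first is neither empty nor everything. By connectedness some $e_*$ belongs to neither. \prfe

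\begin{lemma}\label{kernel}
For two free orbits $z,z'$ with $L=L_*$ let $W(z,z')=-ee'\langle h_>\rangle$, $d=z-z'$ and $\bar e=(e+e')/2$. If $d\ne0$ and $\bar e-e_*$ are small, the orbits cross twice per period, $|\psi-\psi'|+|v-v'|\gtrsim|d|$, and
\[
W=-P(\bar e)+V(\bar e,d),\qquad V\asymp|d|,\qquad|\partial_{\bar e}^i\partial_d^jV|\lesssim|d|^{1-j}\quad(i,j\le2),
\]
where $V$ is even in $d$.
\end{lemma}

\prf Let $\eta(t)$ be the linearization of $\psi-\psi'$ in $d$. If $d$ has a nonzero $e$-component, $\eta$ has opposite signs at the pericentre and the apocentre. Otherwise $\eta$ is a multiple of $\dot\psi$. In both cases it changes sign, so it has exactly two zeros, both simple. Write
\[
2h_>=h+h'+{\rm sign}(\psi-\psi')(h-h').
\]
The term $h+h'$ contributes a smooth even function of $d$. The last term contributes $|d|$ times a function which is smooth in $(\bar e,|d|,d/|d|)$, since the zeros are simple. After an integration by parts, its leading part in $W$ is
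\[
-\frac{e^2}2\big\langle{\rm sign}(\eta)(h_\psi\eta+h_v\dot\eta)\big\rangle
=\frac{e^2}2\Big\langle|\eta|\Big(\frac{d}{dt}h_v-h_\psi\Big)\Big\rangle=-\frac12\big\langle|\eta|(Ub)_\psi\big\rangle .
\]
Here we used $1-v^2=U/e^2$ and $\dot v=-U_\psi/(2e^2)$. Since $Ub=r^{-1}+L_*^2r^{-3}$ is strictly decreasing, the result is $\asymp|d|$. \prfe

\noindent{\bf The shell.} Fix a compact interval $K\subset(0,\pi/2)$ whose interior contains the orbit $(e_*,L_*)$, and fix $\varphi_0\in(\max K,\pi/2)$. Let $\gamma$ be the ray with $\varphi_\gamma(0)=-\varphi_0$. {\it Pass} $j=0,1,\dots$ is the time interval in which $\varphi_\gamma+\varphi_0\in[j\pi,(j+1)\pi]$. Fix a smooth $\zeta\ge0$ with support in $[1,2]^3$ and integral $1$. The shell is the part $F_0$ of the solution with datum
\begin{equation}\label{shell}
F_0^{\rm in}=\eps\sigma^{-22}\zeta\Big(\frac{\theta-\vartheta_*+\varphi_0}\sigma,\frac{e-e_*}\sigma,\frac{L-L_*}{\sigma^{20}}\Big),\qquad\sigma=\ell^{-48}.
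\end{equation}
It has particle number $\eps$ and satisfies (\ref{small}).

We allow further matter to be present, and call it {\it light} if the following conditions hold. Its particles have $|v|=1-o(1)$ when $\psi\in K$. It satisfies $\int\max E\,d\nu\le e^{-\ell^8/2}$, the maximum being taken over any time interval of length $4$. Finally, $B\ge1/2$ and $\delta\le\ell^8/10$.

\begin{proposition}\label{pump}
As long as the further matter is light and $t\le4\ell^{12}/\eps$, the shell particles stay $o(1)$-close to the orbit $(e_*,L_*)$, and the shell contributes $O(\eps\sigma^{-2})$ to $\varrho_0$. Each pass lasts $\pi+O(\eps)$. The gain of $\gamma$ due to the shell is $a_j=\pi\eps(\kappa+o(1))$ in the complete pass $j$, and $O(\eps)$ in any part of a pass.
\end{proposition}

\prf Let $\mu_n$ be the normalized distribution of $z$ in the shell at time $n\pi$, and let $z_n=(\theta_n,e_n)$ be its mean. We assume, and then improve, that $\mu_n$ is supported within $\sigma^{1/4}$ of $z_n$ and that $|e_n-e_*|\le\sigma^{1/4}$. Since $F_0$ is transported, $\int F_0\,dL\lesssim\eps\sigma^{-2}$ at all times. This gives the bound on $\varrho_0$ and shows that $\mu_n$ has density $O(\sigma^{-2})$. Put $T=\ell^{12}=\sigma^{-1/4}$, so that $n\eps\lesssim T$.

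{\it Step 1: one period.} In (\ref{H1}) keep only the shell. The gradient of the remainder is $O(\eps^2\sigma^{-2})$, apart from terms due to the light matter. Their integral over a period along a shell particle is $O(e^{-\ell^8/2})$, because the crossings are transversal. Hence during one period each shell particle stays $O(\sigma^{20})$-close, in $\psi$ and $\dot\psi$, to the free orbit with $L=L_*$ and the same initial $z$. With $\nabla^\perp=(\partial_e,-\partial_\theta)$, we claim that its increment is
\begin{equation}\label{step}
\Delta z=(\pi,0)+\pi\eps\int\nabla_z^\perp W(z,z')\,d\mu_n(z')+O(\eps\sigma^8).
\end{equation}

The gradient of the integral in (\ref{H1}) has two parts. One is the integral of a bounded function which is smooth on either side of $\psi=\psi'$. The other comes from the jump of $h_>$ and equals
\[
\nabla_z\psi\iint ee'b\,(v^2-v'^2)F_0'\,dp'dL' .
\]
Sort the particles $z'$ by their position at time $n\pi$. By the bound on $\int F_0\,dL$, those with $|z-z'|\le\sigma^{10}$ contribute $O(\eps\sigma^8)$ to both sides of (\ref{step}). For the others, Lemma \ref{kernel} shows that the true and the free crossing times differ by $O(\sigma^{10})$. The time integral of the jump term is, up to a relative error $O(\sigma^{10})$, a sum over crossings of the smooth quantities $\pm\nabla_z\psi\,ee'b(v+v')$. So each such particle contributes $\pi\nabla^\perp W+O(\sigma^{10})$, unless a crossing lies within $O(\sigma^{10})$ of an end of the period. In that case it contributes $O(1)$, and $|\psi-\psi'|\lesssim\sigma^{10}$ at time $n\pi$. The number of these exceptional particles is $O(\eps\sigma^8)$. This proves (\ref{step}).

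{\it Step 2: concentration in the mean.} We average (\ref{step}) over $\mu_n$. Since $\nabla_dV$ is odd in $d$, its contribution cancels. Thus $e_{n+1}-e_n=O(\eps\sigma^8)$, and $e_n=e_*+O(\sigma)$.

Next consider $\iint W\,d\mu_nd\mu_n$. Its first variation under the main term of (\ref{step}) vanishes, because $\nabla u\cdot\nabla^\perp u=0$ for $u=\int W(\cdot,z')\,d\mu_n(z')$. The Taylor remainder is at most $C\iint\eps^2|d|^{-1}d\mu_nd\mu_n\lesssim\eps^2\sigma^{-2}$. So this functional changes by $O(\eps\sigma^8)$ per period. Moreover
\[
\iint P(\bar e)\,d\mu_nd\mu_n=P(e_n)+O\Big(\iint|d|^2d\mu_nd\mu_n\Big).
\]
Since $V\asymp|d|$ and $|d|\le2\sigma^{1/4}$, it follows that
\begin{equation}\label{conc}
\int|z-z_n|\,d\mu_n\lesssim\sigma+T\sigma^8\lesssim\sigma,\qquad
\theta_{n+1}-\theta_n=\pi+\pi\eps\big(\omega(e_*)+O(\sigma)\big).
\end{equation}

{\it Step 3: the support.} For a shell particle put $\xi=z-z_n=(\xi_\theta,\xi_e)$. With $z_*=(0,e_*)$ define
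\[
\mathcal K(\xi)=W(z_*+\xi,z_*)+P(e_*)-\omega(e_*)\xi_e\asymp|\xi| .
\]
Let $|\xi|\ge\sigma^{1/2}$. Split the integral in (\ref{step}) according to whether $|z'-z_n|\le|\xi|/2$ or not. Lemma \ref{kernel} and (\ref{conc}) give
\[
\Delta\xi=\pi\eps\nabla^\perp\mathcal K(\xi)+O(\eps\sigma/|\xi|).
\]
Therefore $\Delta(\mathcal K^2)=O(\eps\sigma)$, and $|\xi|^2\lesssim\sigma T=\sigma^{3/4}$ at all times. This improves our assumptions.

{\it Step 4: the ray.} Along $\gamma$ the light matter changes $c$ by $O(e^{-\ell^8/4})$ when $\psi\ge e^{-\ell^8/4}$. Since $c\ge\frac12e^{-\ell^8/10}$, the time spent at smaller $\psi$ is $o(\eps)$. The shell contributes $-2mb-\delta$ to $c$ at first order. So the increment of $\varphi_\gamma$ over a period is $\pi+\pi\eps(k(\vartheta_n)+o(1))$, where $\vartheta_n=\theta_n-\varphi_\gamma(n\pi)$. By (\ref{conc}),
\[
\vartheta_{n+1}=\vartheta_n+\pi\eps\big(k(\vartheta_*)-k(\vartheta_n)+o(1)\big),\qquad\vartheta_0=\vartheta_*+O(\sigma).
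\]
As $k'(\vartheta_*)>0$, we have $\vartheta_n=\vartheta_*+o(1)$ for all $n$. The statements on the gain now follow from (\ref{cross}) and Lemma \ref{res}. \prfe

\noindent{\it Proof of Theorem \ref{T1}:} Take the datum (\ref{shell}) alone. While the conclusions of Proposition \ref{pump} hold, $B-1$ and $\delta$ are $O(\eps)$. So the proposition and Lemma \ref{cont} apply up to $t=4\ell^{12}/\eps$, and $\gamma$ is the required ray. \prfe

\section{Proof of Theorem \ref{T2}}

We fix the parameters
\[
\alpha=\ell^{-8},\quad N=\lceil5\ell^9\rceil,\quad J=\lceil\ell^{12}/\eps\rceil,\quad\Omega_*=\tfrac52\log\ell,\quad\lambda_+=e^{-\ell^{11}}.
\]
For $1\le n\le N+1$ let $w_n=e^{-\ell^8}\eps^{10n}$ and $E_n=\eps^{-5}/w_n$. For $0\le\lambda\le\lambda_+$ let
\[
x_n=\lambda(1-\alpha)^n\quad(n\le N),\qquad x_{N+1}=\ell^{-4}\eps\sum_{n\le N}x_n .
\]
To the shell we add $N+1$ ingoing beams,
\[
F_n^{\rm in}=C_\zeta\,x_nE_n^{-2}\,\zeta\Big(\frac{\varphi_0-\psi}{w_n},\frac{-p}{E_n},L\Big),
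\]
where the absolute constant $C_\zeta$ is chosen so that
\begin{equation}\label{norm}
\int\frac{4|p|}{\varphi_0-\psi}\,d\nu_n=x_n .
\end{equation}
Since $E_n$ and $1/w_n$ are at most $e^{C\ell^{10}}$, the bound (\ref{small}) holds uniformly in $\lambda$. It remains to choose $\lambda$.

We label the rays by $y=\varphi(0)+\varphi_0$, so that $\gamma$ has $y=0$, and we normalize their frequency as $E=By_\varphi$. A beam particle is also given an unfolded position $\varphi$, equal to $-\psi$ when $v<0$ and to $\psi$ when $v\ge0$, modulo $\pi$. It satisfies $\dot\varphi=c|v|$ and jumps forward at the turning points. Its label is $y(t,\varphi)$. The objects of {\it class} $n$ are the particles of beam $n$ and the rays with $\eps^5w_n<y\le\eps^{-5}w_n$. Class $N+1$ also contains the rays with smaller $y\ge0$. The classes of rays partition the interval $[0,\eps^{-5}w_1]$.

Two such objects with different labels cross when $\varphi+\varphi'\in\pi\mathbb Z$. We call the crossing {\it central} if this is an even multiple of $\pi$; the other crossings take place near infinity. Let $\Gamma_n(t)$ be the gain of $\gamma$ up to time $t$ due to the shell and to central crossings with the beams $i<n$. Put
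\[
G_n=e^{\Gamma_n},\qquad D_n=w_n/G_n,\qquad X_n=x_nG_n^2 .
\]
These will be the blueshift, the width, and the mass per unit width of beam $n$. Let $\chi_n(j)$ be the gain of $\gamma$ from central crossings with beam $n$ in pass $j$, and set
\[
\Omega_n(j)=\sum_{i<n}\chi_i(j),\qquad\Omega(j)=\Omega_{N+1}(j).
\]
Write $X_{n,j}$ for the value of $X_n$ at the end of pass $j$, with $X_{n,-1}=x_n$, and put $I_{n,j}=\sum_{0\le i\le j}X_{n,i}$. By definition
\begin{equation}\label{rec}
X_{n,j}=X_{n,j-1}\exp\big(2a_j+2\Omega_n(j)\big).
\end{equation}

Let $t_j$ be the beginning of pass $j$, and let $t_j^*$ be the first later time at which $\gamma$ reaches $\psi=\rho_j:=\eps^{-5}D_{N+1}(t_j)$. A time $t$ in a pass $j\le J$ is {\it admissible} if
\begin{itemize}
\item[(a)] $\Omega(i)\le1$ for all $i<j$;
\item[(b)] the part of $\Omega(j)$ accumulated up to $t$ is at most $\Omega_*+1$;
\item[(c)] either $t\le t_j^*$ or $\Omega(j)\le1$.
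\end{itemize}
We shall prove by induction that in such a pass
\begin{equation}\tag{$H_j$}
I_{n,j-1}\le2\alpha\quad(n\le N),\qquad I_{N+1,j-1}\le\ell^{-3}.
\end{equation}

\begin{proposition}\label{trans}
Assume $(H_j)$. Then the solution exists for as long as the time is admissible in pass $j$, and up to any such time the following statements hold.
\begin{itemize}
\item[(i)] Every object of class $n$ satisfies $\log(E(t)/E(0))=\Gamma_n(t)+O(\ell^{-2})$.
\item[(ii)] The label of every beam particle satisfies $y(t)=y(0)(1+O(\eps))$.
\item[(iii)] At time $t_i^*$, $i\le j$, the ray $\gamma$ has completed its central crossings with the beams $n\le N$ in pass $i$, and $\chi_n(i)=X_n(t_i^*)(1+O(\ell^{-2}))$.
\end{itemize}
\end{proposition}

\prf We assume that the error in (i) is at most $1$, that the labels of beam $n$ lie in $[w_n/2,3w_n]$, and that the beams are light. Then Proposition \ref{pump} applies. We shall improve these assumptions, and existence then follows from Lemma \ref{cont}.

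{\it Step 1: sizes.} We have $\Gamma_n\ge-C\eps$. Also $\Gamma_n$ increases with $n$, so that $D_{n+1}\le\eps^{10}D_n$. Within one pass $G_n$ varies by a factor $O(\ell^{5/2})$. By $(H_j)$ and admissibility, $X_n\lesssim\ell^{-3}$ for all $n$, with one exception: on $[t_j,t_j^*]$ we only know $X_{N+1}\lesssim\ell^2$.

The particles of beam $n$ have $E\asymp\eps^{-5}/D_n$. By (\ref{part}) they satisfy $\min(\psi,\pi/2-\psi)\gtrsim\eps^5D_n$. The beam has mass $\asymp X_nD_n$. Since $F_n\lesssim x_nE_n^{-2}$, it contributes $O(X_n)$ to $\varrho_0$, and therefore $O(\ell X_n)$ to $\delta$.

The position of an object with label $y$ is given by
\begin{equation}\label{dist}
\varphi-\varphi_\gamma=\int_0^y\frac BE\,dy',
\end{equation}
the integral being taken over rays. This has three consequences. Objects of class $n$ are within $C\eps^{-5}D_n$ of $\gamma$, and within $CD_n$ if $y\le4w_n$. Objects with label outside $[w_n/4,4w_n]$ are at distance $\gtrsim D_n$ from beam $n$. Objects of a class $i<n$ are at distance $\gtrsim\eps^{-5}D_n$ from beam $n$.

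In particular the beams are disjoint in $\varphi$, so at most two of them are present at any $\psi$. On $[t_j,t_j^*]$ the last beam lies in $\psi\ge\rho_j/2$ and has mass $\lesssim\ell^2\eps^5\rho_j$. As $\psi b\le1$, we obtain
\begin{equation}\label{B}
B=1+O(\ell^{-3}),\qquad\delta\lesssim\ell^7,\qquad\varrho_0\lesssim\ell^2 .
\end{equation}
The total mass of the beams is $O(\ell^2w_1)$, and they have $|v|=1-o(1)$ in $K$. This improves the assumption that they are light. By (\ref{dist}), at time $t_i^*$ every beam $n\le N$ is ahead of $\gamma$ by much more than $\rho_i$. This gives the first part of (iii).

{\it Step 2: turning points.} A beam particle can have $|v|\le1/2$ only where $\min(\psi,\pi/2-\psi)\asymp1/E$. At such points $\varrho_0=o(1)$, since the last beam is not near them during $[t_j,t_j^*]$. So the first term dominates in (\ref{vdot}). We get $\dot v\asymp cE$ near the centre and $-\dot v\asymp cE$ near infinity. Thus the particle turns exactly once at each end, and $\int c\,dt\lesssim1/E$ over each turning region. Elsewhere $c\,dt\le2|d\psi|$ and $1-|v|\lesssim U/E^2$. It follows that, in one pass,
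\begin{equation}\label{turn}
\int c(1-|v|)\,dt+\text{jumps of }\varphi\lesssim\ell^C\eps^5D_n,\qquad\int_{\psi\le CD_n}\frac{c\,dt}\psi\lesssim\ell .
\end{equation}
Since $y_\varphi\lesssim G_n$, the label changes by $O(\ell^C\eps^5w_n)$ per pass. There are at most $J+1$ passes, and (ii) follows. The jumps are also much shorter than the distances found in Step 1. Hence an object with label outside $[w_n/4,4w_n]$ crosses each particle of beam $n$ once centrally and once near infinity in every pass.

{\it Step 3: gains.} Let $O$ be an object of class $n$. We go through the contributions to its gain, using (\ref{Edot}) and (\ref{cross}).

Crossings near infinity with the beams $i\ne n$ contribute at most a polylogarithmic multiple of $w_1$ per pass. Central crossings with a beam $i>n$ take place at $\psi\gtrsim\eps^{-5}D_i$ and contribute $O(\eps^5X_i)$ per pass. Both are negligible after summation over all beams and passes.

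Let $i<n$. Then $O$ is within $C\eps^5D_i$ of $\gamma$. Both cross a given particle of beam $i$ centrally at $\psi\asymp D_i$, with $v=-1+O(\eps^4)$ and $v'=1+O(\eps^4)$. Between the two events that particle moves by $O(\eps^5D_i)$. By (\ref{field}), (\ref{Edot}) and (\ref{B}), the logarithms of $b$, $B$ and $E'$ change along it at a rate $O(\ell^2c/\psi)$. Hence the two values of (\ref{cross}) agree up to a relative error $O(\eps^4)$. At any instant, the particles already crossed by only one of $O$ and $\gamma$ fill an interval of length $O(\eps^5D_i)$ and account for a gain $O(\eps^5X_i)$. The same comparison applies to the shell, where the two events are $O(\eps^{-5}D_1)$ apart and $v'$ is controlled by (\ref{vdot}). The total absolute gain involved is $O(J)$. So the shell and the central crossings with the beams $i<n$ contribute $\Gamma_n(t)+O(\eps^2)$.

It remains to consider beam $n$ itself. If the label of $O$ is outside $[w_n/4,4w_n]$, the crossings are at $\psi\gtrsim D_n$ and contribute $O(X_n)$ per pass. Otherwise $O$ is within $CD_n$ of the whole beam, and we use (\ref{Edot}) with the density bound $O(X_n)$.
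\begin{itemize}
\item The region $\psi\le CD_n$ contributes $O(\ell X_n)$, by (\ref{turn}) and the lower bound for $\psi$ on the beam.
\item The region $\pi/2-\psi\le CD_n$ contributes $O(X_nD_n)$.
\item Elsewhere $O$ and the beam move in the same direction. Then $|v-v'|(1-vv')\lesssim U^2(\eps^5D_n)^4$, and the contribution is $O(\eps^5X_n)$.
\end{itemize}
Here $X_n$ stands for its maximum over the part of the pass in question. For $n=N+1$ and $t\in[t_j,t_j^*]$ the beam stays in $\psi\ge\rho_j/2$, so in all cases its contribution on this interval is $O(\eps^4)$. Summing over the passes, beam $n$ contributes $O(\ell I_{n,j-1}+\ell\cdot\ell^{-3})=O(\ell^{-2})$. This proves (i).

{\it Step 4: the value of $\chi_n$.} When $\gamma$ crosses a particle of beam $n\le N$ centrally in pass $i$, it has already crossed the shell and the earlier beams. So $G_n$ has its value at $t_i^*$. By (i), (ii), (\ref{dist}) and (\ref{B}),
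\[
2\psi=\frac{y'(0)}{G_n}\big(1+O(\ell^{-2})\big),\qquad E'=|p'(0)|\,G_n\big(1+O(\ell^{-2})\big).
\]
The rays of the later classes contribute only $O(\eps^5D_n)$ to (\ref{dist}). Thus (\ref{cross}) equals $4G_n^2|p'(0)|/y'(0)$ up to a factor $1+O(\ell^{-2})$, and (iii) follows from (\ref{norm}). \prfe

The dynamics is now reduced to the recursion (\ref{rec}).

\begin{lemma}\label{casc}
Let $\lambda>0$. Assume $(H_j)$, and that pass $j$ is complete and admissible. Then $(H_{j+1})$ holds and $j\lesssim\eps^{-1}\log(1/\lambda)$. If $\Omega(j)\ge1/3$, then $X_{N+1,j}\asymp\ell^{-4}$. If moreover $t_{j+1}^*$ is admissible, then
\begin{equation}\label{back}
\Omega(j)=\tfrac12\big(1-e^{-2\Omega(j+1)}\big)+o(1).
\end{equation}
\end{lemma}

\prf Let $0\le i\le j$ and $n\le N$. Proposition \ref{trans} gives $\chi_n(i)=X_{n,i}(1+O(\ell^{-2}))$, and (\ref{rec}) gives $I_{n,j}\lesssim\alpha$. For $n<N$,
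\begin{equation}\label{ratio}
X_{n+1,i}=(1-\alpha)X_{n,i}\exp\Big(2\sum_{i'\le i}\chi_n(i')\Big)=X_{n,i}\,e^{O(\alpha)}.
\end{equation}
Put $S_i=\sum_{n\le N}X_{n,i}$. Since $N\ge1/\alpha$, (\ref{ratio}) implies $X_{n,i}\lesssim\alpha S_i$. We may therefore evaluate the sum in (\ref{rec}) as a Riemann sum:
\begin{equation}\label{S}
e^{2a_i}S_{i-1}=\sum_{n\le N}X_{n,i}\,e^{-2\Omega_n(i)}=\tfrac12\big(1-e^{-2S_i}\big)+O(\ell^{-2}S_i^2).
\end{equation}
Define
\[
Z_i=S_{-1}\exp\Big(2\sum_{i'\le i}a_{i'}\Big),\qquad Y_i=Z_i/S_i,\qquad Y_{-1}=1 .
\]
As $S_i\le1+o(1)$, (\ref{S}) yields
\begin{equation}\label{Y}
Y_{i-1}-Y_i\asymp Z_i,\qquad\log\frac{Y_{i-1}}{Y_i}=S_i+O(S_i^2+\ell^{-2}S_i)\asymp S_i .
\end{equation}
It also yields $1/S_{i-1}-1/S_i\gtrsim1$, whence $\sum_iS_i^2\lesssim1$.

Since $Z_j\le S_j\lesssim1$ and $a_i\asymp\eps$, we get $j\lesssim\eps^{-1}\log(1/\lambda)$. Summing the first relation in (\ref{Y}) gives
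\[
1-Y_j\asymp Z_j\min(j+1,1/\eps).
\]
If $j\le1/\eps$, then $Z_j\lesssim\lambda/\alpha\ll\eps$. Hence $Z_j\lesssim\eps$ in all cases, and $Z_j\asymp\eps$ if $Y_j\le1/2$. In particular $Y_j\gtrsim\eps$. By (\ref{Y}), $\sum_iS_i\lesssim\ell$ and
\[
\exp\Big(\sum_{i\le j}\Omega(i)\Big)\asymp1/Y_j .
\]
These conclusions hold equally with any $i\le j$ in place of $j$.

For the last beam we obtain $X_{N+1,i}\asymp\ell^{-4}\eps Z_i/Y_i^2$. So, by (\ref{Y}),
\[
I_{N+1,j}\lesssim\ell^{-4}\eps\sum_{i\le j}\Big(\frac1{Y_i}-\frac1{Y_{i-1}}\Big)\lesssim\ell^{-4}.
\]
If $\Omega(j)\ge1/3$, then $Y_j\asymp Z_j\asymp\eps$, and therefore $X_{N+1,j}\asymp\ell^{-4}$.

Likewise $X_{N,i}\lesssim(1-\alpha)^NZ_i/Y_i^2\lesssim\eps^4$, so that $I_{N,j}\le\alpha$. For $n<N$ we use (\ref{ratio}) and the inequality $2\sum_{i\le j}X_{n,i}I_{n,i}\ge I_{n,j}^2$ to find
\[
I_{n+1,j}\ge(1-\alpha)\big(I_{n,j}+0.9\,I_{n,j}^2\big).
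\]
If $I_{n,j}>2\alpha$ for some $n$, this gives $I_{n+1,j}\ge I_{n,j}$, and by iteration $I_{N,j}>2\alpha$, which is false. This proves $(H_{j+1})$.

Finally apply Proposition \ref{trans} in pass $j+1$. It gives $\chi_n(j+1)\lesssim\ell^{-3}$ and
\[
S_j=\big(1+O(\ell^{-2})\big)\sum_{n\le N}\chi_n(j+1)\,e^{-2\Omega_n(j+1)} .
\]
This is again a Riemann sum, and (\ref{back}) follows. \prfe

\noindent{\it Proof of Theorem \ref{T2}:} The condition $(H_0)$ is trivial, and so is every $(H_j)$ if $\lambda=0$. By Proposition \ref{trans} and Lemma \ref{casc}, the solution exists at all admissible times.

{\it Choice of $\lambda$.} Let $\mathcal S$ be the set of $\lambda\in[0,\lambda_+]$ for which the solution reaches $t_J^*$ with $\Omega(j)<1$ for $j<J$ and $\Omega(J)<\Omega_*$. It contains $0$, and it is relatively open by Cauchy stability. It does not contain $\lambda_+$, since Lemma \ref{casc} would then give $J\lesssim\ell^{11}/\eps$. Let $\lambda_*>0$ be the smallest number not in $\mathcal S$.

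For $0<\lambda<\lambda_*$, (\ref{back}) shows that $\Omega(j)\le2/3$ for all $j<J$. By continuous dependence, the solution with $\lambda=\lambda_*$ obeys the same bound, and $\Omega(J)\le\Omega_*$, for as long as it exists. It therefore remains admissible and reaches $t_*:=t_J^*\le4\ell^{12}/\eps$. Since $\lambda_*\notin\mathcal S$, we must have $\Omega(J)=\Omega_*$. By (\ref{back}), $\Omega(J-1)=1/2+o(1)$. Hence $X_{N+1,J-1}\asymp\ell^{-4}$ and
\[
X_{N+1}(t_*)\asymp\ell^{-4}e^{2\Omega_*}=\ell .
\]

Put $D=D_{N+1}(t_*)$ and $\bar E=\eps^{-5}/D$, and let $r_\gamma\gtrsim\eps^{-5}D$ be the small radius of $\gamma$ at time $t_*$. At that time the only matter in $r\le r_\gamma$ is the last beam. It lies in $r_\gamma-C_0D<r<r_\gamma$ for some constant $C_0$, and it satisfies
\begin{equation}\label{last}
v=-1+o(1),\qquad E\asymp\bar E,\qquad F\lesssim\ell\bar E^{-2},\qquad m(t_*,r_\gamma)\asymp\ell D .
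\end{equation}

{\it The trapped sphere.} In the development of a slightly larger ball use ingoing coordinates,
\[
g=-Ae^{2\beta}d\tau^2+2e^\beta d\tau\,dr+r^2d\omega^2 ,
\]
normalized by $\tau=r$ on $\{t=t_*\}$. On that slice $e^\beta=1/A=1+o(1)$. These are valid coordinates, since $r$ keeps decreasing along ingoing rays by Raychaudhuri's equation. For the same reason, a sphere with $A<0$ is trapped. Suppose that there is no such sphere.

The ray $\tau=r_\gamma-C_0D$ travels in a region isometric to AdS. Consider the outgoing ray which leaves it at $r=D$. Let $\mathcal R$ be the part of the strip $r_\gamma-C_0D\le\tau\le r_\gamma$ which lies between $\{t=t_*\}$ and this outgoing ray. Since $A\ge0$, we have $D\le r\le r_\gamma$ in $\mathcal R$. All particles in $\mathcal R$ belong to the last beam.

Let $\varpi>0$ be the momentum conjugate to $r$ in these coordinates, and put $q=(1+L^2/r^2)/\varpi$. Initially $q=E(1-v)\asymp\bar E$. Set
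\[
Q_1=\iint\varpi F\,d\varpi\,dL,\qquad Q_2=\iint qF\,d\varpi\,dL .
\]
The field equations along the ingoing rays are
\[
r\beta_r=Q_1,\qquad2m_r=AQ_1+Q_2 .
\]
With $s$ denoting proper time, the particles satisfy $dr/ds=(A\varpi-q)/2$ and
\[
\frac{d\log q}{ds}=\frac\varpi{2r}\Big(1+3r^2-A-Q_2-\frac{2AL^2}{r^2+L^2}\Big)+\frac{qQ_1}{2r}.
\]
As long as $A\le2$ and $q$ stays within a factor $2$ of its initial value, (\ref{last}) gives
\[
\varpi/q\lesssim(\bar Er)^{-2},\qquad Q_1+Q_2\lesssim\ell(\bar Er)^{-2}.
\]
Now $\bar Er\ge\eps^{-5}$ in $\mathcal R$. Integrating in $r$, we find that $\log q$ changes by $O(\ell\eps^{10})$ along particles. Along ingoing rays, $\beta$ changes by $O(\ell\eps^{10})$ and $m$ by $O(\ell\eps^{10}D)$. This improves both assumptions. In particular the volume is finite, and by (EP) the whole of $\mathcal R$ lies in the development.

On the outgoing boundary of $\mathcal R$ we have $dr/d\tau=Ae^\beta/2\le2$. So this boundary meets $\gamma$ at a radius $r\le(1+2C_0)D$. At that point $m\gtrsim\ell D$, by (\ref{last}). Hence
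\[
A=1+r^2-\frac{2m}r<0
\]
there, if $\eps$ is small. This is a contradiction, and the development contains a trapped sphere. \prfe

\end{document}
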